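# Tracking controllability for the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stress exerted by a viscous incompressible fluid on a no-slip wall can be prescribed from a distance. In any smooth bounded domain of dimension $d\ge2$, a control acting on an arbitrarily small part of the boundary makes the shear on the remaining wall follow any compatible continuous target, uniformly in time and space and to any accuracy. No smallness is assumed. The wall pressure is tracked approximately at the same time, and finitely many resultants, such as the drag and lift on an obstacle, are tracked exactly.

We also prove a Runge theorem for the nonlinear equations. A solution defined near a compact set with connected complement can be approximated there by solutions defined in the whole space.

Both results follow from one principle: a force acting in a connected open set can be replaced by a force acting in any open subset of it, with an arbitrarily small effect outside the set. The proof uses the Stokes drift of rapidly oscillating multipoles of high order.

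## I. Introduction

We consider the controlled Navier–Stokes system
$$
\begin{cases}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \operatorname{div}u=0&\text{in }(0,T)\times\Omega,\\
u=v1_\gamma&\text{on }(0,T)\times\partial\Omega,\\
u(0)=0&\text{in }\Omega.
\end{cases}\tag{1}
$$
Here $\Omega\subset\mathbb R^d$, $d\ge2$, is bounded, connected and of class $C^\infty$, with outer normal $\nu$. The time $T>0$ is arbitrary, and the control $v$ acts on a nonempty relatively open set $\gamma\subset\partial\Omega$.

On the fixed wall the stress vector is $\partial_\nu u-p\nu$, and the shear $\partial_\nu u$ is tangential. The *tracking*, or *sidewise*, control problem asks for a control such that
$$
\partial_\nu u=w,\qquad p=\vartheta\qquad\text{on }(0,T)\times(\partial\Omega\setminus\gamma),\tag{2}
$$
exactly or approximately, for given targets $w$ and $\vartheta$. These quantities govern skin friction, separation, drag and lift.

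For the heat equation, Bárcena-Petisco and Zuazua [1] proved approximate tracking of the boundary flux in every dimension, by duality and Holmgren's theorem. They raised the question of extensions to nonlinear models and to the Stokes system. In one space dimension, flatness provides explicit controls [2], also for some quasilinear equations [3], and Davron and Lissy [4] determined the exactly trackable signals of the heat equation. Moving sensors are treated in [5] and waves in [6].

For the Stokes system, duality again reduces approximate tracking to unique continuation, for which see [7]. This does not settle the nonlinear problem, even for small targets, because the linear controls become unbounded as the error tends to zero. The conclusion can also be false. For $y_t-\Delta y+y^3=0$, the state away from the control region obeys a bound independent of the control (see [8]), so large fluxes cannot be approached.

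Most controllability results for fluids concern the state at the final time. Examples are [9], [10] for the Euler equations, [11] for local control with no-slip walls, [12] for Navier slip conditions, and [13] for no-slip walls with a small additional force. The results closest to tracking that we know concern the transport of a patch of perfect fluid [14], the trajectories of rigid bodies in a planar perfect fluid [15], and Lagrangian trajectories on the torus under forces acting everywhere [16]. Runge theorems are known for linear parabolic equations [17] and for the unsteady Stokes system [18]. We know of no earlier result on (2) for arbitrary targets, and of no Runge theorem for large solutions of the Navier–Stokes equations.

First, in Section II, we state a theorem on the relocation of forces. From it we deduce the tracking theorem (Theorem II.2) and the Runge theorem (Theorem II.3).

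Second, in Section III, we construct the flows behind the proof. Outside a ball they are potential up to an exponentially small error. They carry nearby fluid into the ball with little distortion, and they do not reach the wall.

Third, in Section IV, we use these flows to move a force across a sphere, and we iterate, as one moves poles in the classical proof of Runge's theorem. Section V lists open problems.

Several ingredients are borrowed. Carrying vorticity to the control region by a fast potential flow is the idea of Coron's return method [9]. Generating Lie brackets by fast oscillations is classical [19]. In fluid mechanics it appears as the Stokes drift [20], and oscillating controls were applied to the Navier–Stokes equations in [21]. We also use incomplete polynomials in the sense of Lorentz [22]. What we add is a way to combine them in which every loss is at most exponential in the order of the multipoles. Such losses are beaten by the decay of the multipoles at a fixed distance.

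## II. Framework for tracking controllability

In this section we fix the functional setting and reduce the main results to Theorem II.1.

### A. The functional setting

Fix a finite exponent $q>d+2$ and put
$$
\begin{aligned}
\mathcal X&=\{u\in W^{1,q}(0,T;L^q(\Omega)^d)\cap L^q(0,T;(W^{2,q}\cap W^{1,q}_0)(\Omega)^d):\operatorname{div}u=0\},\\
\mathcal P&=L^q(0,T;W^{1,q}(\Omega)),\qquad \mathcal F=L^q((0,T)\times\Omega)^d .
\end{aligned}
$$
Let $\mathcal X_0$ consist of the velocities with $u(0)=0$, and $\mathcal P_0$ of the pressures with zero spatial mean. Let $\mathcal F(O)$ consist of the forces vanishing outside $(0,T)\times O$. We write $B_r=B(0,r)$ and
$$
\mathcal N(u,p)=u_t-\Delta u+(u\cdot\nabla)u+\nabla p .
$$
A *strong solution* is one with the Sobolev regularity of $\mathcal X\times\mathcal P$. In Section II-C this regularity is required only locally in space.

We use three standard facts.

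* **(F1)** $\mathcal X$ embeds continuously in $C([0,T];C^1(\overline\Omega))$ [23, Ch. II, Lemma 3.3].
* **(F2)** The map $(u,p)\mapsto u_t-\Delta u+\nabla p$ is an isomorphism from $\mathcal X_0\times\mathcal P_0$ onto $\mathcal F$ [24], [25].
* **(F3)** On a smooth bounded connected open set $H$ there is a linear operator $\mathcal B$, defined on functions of mean zero, with $\operatorname{div}\mathcal Bg=g$. It is bounded from $W^{j,q}_0(H)$ to $W^{j+1,q}_0(H)^d$ for every $j\ge0$. This is Bogovskii's operator [26, Section III.3].

To describe the outputs that will be tracked exactly, fix $k\ge0$ fields $\xi_1,\dots,\xi_k\in C^\infty(\partial\Omega;\mathbb R^d)$. We assume that *their normal components $\xi_i\cdot\nu$ are linearly independent and have mean zero*. Define $\ell=(\ell_1,\dots,\ell_k)$ by
$$
\ell_i(u,p)(t)=\int_{\partial\Omega}(\partial_\nu u-p\nu)\cdot\xi_i .
$$

Let $\mathcal O\subset\Omega$ be open. An *$\varepsilon$-modification in $\mathcal O$* of $(u,p)\in\mathcal X\times\mathcal P$ is a pair
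$$
(\tilde u,\tilde p)=(u,p)+(m,\pi)+(z,\zeta),\qquad (m,\pi),(z,\zeta)\in\mathcal X_0\times\mathcal P,
$$
with the following properties:

* $\|m\|_{\mathcal X}+\|\pi\|_{\mathcal P}<\varepsilon$ and $\ell(m,\pi)=0$;
* $z(T)=0$, and $(z,\zeta)$ vanishes for $x$ outside some compact subset of $\mathcal O$.

No bound is imposed on $(z,\zeta)$. A modification preserves the initial state and $\ell$. An $\varepsilon'$-modification of an $\varepsilon$-modification is an $(\varepsilon+\varepsilon')$-modification.

**Theorem II.1 (Relocation of forces).** *Let $\omega\subset\mathcal O\subset\Omega$ be nonempty open sets, with $\mathcal O$ connected. Let $(u,p)\in\mathcal X\times\mathcal P$ satisfy $\mathcal N(u,p)\in\mathcal F(\mathcal O)$. Then, for every $\varepsilon>0$, this pair has an $\varepsilon$-modification $(\tilde u,\tilde p)$ in $\mathcal O$ such that $\mathcal N(\tilde u,\tilde p)\in\mathcal F(\omega)$.*

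The proof occupies Sections III and IV.

### B. Tracking control of the wall stress

Besides (1), we consider a control acting in a nonempty open set $\omega\subset\Omega$:
$$
\mathcal N(u,p)=f1_\omega,\qquad\operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .\tag{3}
$$

**Theorem II.2 (Global tracking control).** *Consider either of the following situations.*

*(a) System (3), where $u_0\in C^\infty(\overline\Omega)^d$ is divergence free and vanishes on $\partial\Omega$. Put $\Gamma=\partial\Omega$.*

*(b) System (1), where the $\xi_i$ vanish on $\gamma$. Put $u_0=0$ and $\Gamma=\partial\Omega\setminus\gamma$.*

*Let $w\in C([0,T]\times\Gamma;\mathbb R^d)$ satisfy $w\cdot\nu=0$ and $w(0)=\partial_\nu u_0$. Let $\vartheta\in L^q(0,T;C(\Gamma))$. For every $\varepsilon>0$ there are a control and a corresponding strong solution $(u,p)$ on $[0,T]$ such that*
$$
\|\partial_\nu u-w\|_{C([0,T]\times\Gamma)}+\|p-\vartheta\|_{L^q(0,T;C(\Gamma))}<\varepsilon\tag{4}
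$$
*and, for almost every $t$,*
$$
\int_\Gamma(\partial_\nu u-p\nu)\cdot\xi_i=\int_\Gamma(w-\vartheta\nu)\cdot\xi_i,\qquad i=1,\dots,k.\tag{5}
$$

The control determines $u$, by the usual energy estimate. It determines $p$ up to a function of time, and (4) holds for a suitable choice of that function.

*Proof.* (a) We first find a pair with the right traces, disregarding the equation. Approximate $w-\partial_\nu u_0$ uniformly by a smooth tangential field $w'$ that vanishes at $t=0$. Extend $w'$ smoothly to $[0,T]\times\overline\Omega$, keeping $w'(0)=0$. Let $\varrho\in C^\infty(\overline\Omega)$ satisfy $\varrho=0$ and $\nabla\varrho=\nu$ on $\partial\Omega$, and set
$$
u^\flat_i=u_{0,i}+\sum_j\partial_j\Big(\tfrac12\varrho^2\,(w'_i\partial_j\varrho-w'_j\partial_i\varrho)\Big).
$$
The expression in parentheses is antisymmetric in $i,j$. Hence $u^\flat\in\mathcal X$, with $u^\flat(0)=u_0$ and $\partial_\nu u^\flat=\partial_\nu u_0+w'$.

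Choose a smooth $p^\flat$ whose trace approximates $\vartheta$ in $L^q(0,T;C(\Gamma))$. The defects
$$
l_i=\ell_i(u^\flat,p^\flat)-\int_\Gamma(w-\vartheta\nu)\cdot\xi_i
$$
are then as small as we wish in $L^q(0,T)$. Fix smooth functions $\chi_j$ with $\int_{\partial\Omega}\chi_j\,\xi_i\cdot\nu=\delta_{ij}$, and add $\sum_jl_j\chi_j$ to $p^\flat$. The resulting pair satisfies (5), and we may arrange that it satisfies (4) with $\varepsilon/2$.

Its residual $\mathcal N(u^\flat,p^\flat)$ belongs to $\mathcal F(\Omega)$. Theorem II.1 with $\mathcal O=\Omega$ now gives the result, by (F1) and the embedding $W^{1,q}(\Omega)\subset C(\overline\Omega)$.

(b) Push the boundary outwards inside a compact part of $\gamma$. This gives a smooth connected domain $\tilde\Omega\supset\Omega$ that coincides with $\Omega$ near $\Gamma$, with $\omega:=\tilde\Omega\setminus\overline\Omega\ne\emptyset$. Extend the $\xi_i$ by zero. Extend $w$ and $\vartheta$ by a bounded linear extension operator $C(\Gamma)\to C(\partial\tilde\Omega)$, and take the tangential part of the extension of $w$. Apply (a) in $\tilde\Omega$, restrict the solution to $\Omega$, and let $v$ be its trace on $\gamma$. ∎

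*Remark (Drag and lift).* Let $\Sigma\subset\Gamma$ be a connected component of $\partial\Omega$, for instance the surface of an obstacle. The coordinate vectors multiplied by $1_\Sigma$ are an admissible choice of the $\xi_i$. By choosing $\vartheta$ we can make $\int_\Sigma(w-\vartheta\nu)$ equal to any element of $L^q(0,T;\mathbb R^d)$. Thus every such history of the total force on $\Sigma$ is produced exactly. In contrast, the exactly trackable signals of the one-dimensional heat equation are Gevrey functions [4].

*Remark (The final state).* In case (a), let $u_T$ be smooth, divergence free and zero on $\partial\Omega$, with $\partial_\nu u_T=w(T)$. In the construction of $u^\flat$, replace $u_0$ by $(1-t/T)u_0+(t/T)u_T$ and take $w'(T)=0$. The same proof then gives $\|u(T)-u_T\|_{C^1}<\varepsilon$ as well. This is an approximate version of the simultaneous problem proposed in [1]. Control of the final state alone is not our subject here.

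### C. Runge approximation

**Theorem II.3 (Runge theorem for the Navier–Stokes equations).** *Let $K\subset\mathbb R^d$ be compact, with connected complement. Let $(u,p)$ be a strong solution of*
$$
\mathcal N(u,p)=0,\qquad\operatorname{div}u=0\tag{6}
$$
*in $(0,T)\times O$, where $O$ is an open neighbourhood of $K$. For every $\varepsilon>0$ there is a strong solution $(\tilde u,\tilde p)$ of (6) in $(0,T)\times\mathbb R^d$ such that*
$$
\sup_{[0,T]\times K}\big(|\tilde u-u|+|\nabla\tilde u-\nabla u|\big)+\|\tilde p-p\|_{L^q(0,T;C(K))}<\varepsilon .
$$

*Proof.* Let $B$ be an open ball containing $K$. We first approximate $(u,p)$ by solutions defined near $\overline B$.

Take $\chi\in C_c^\infty(O)$ equal to $1$ near $K$. The function $\nabla\chi\cdot u=\operatorname{div}(\chi u)$ has mean zero. Since $\mathbb R^d\setminus K$ is connected, the support of $\nabla\chi$ lies in a smooth bounded connected open set $H$ with $\overline H\cap K=\emptyset$. Using (F3) on $H$, put
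$$
u^\flat=\chi u-\mathcal B(\nabla\chi\cdot u),\qquad p^\flat=\chi p .
$$
Let $\Omega$ be a ball containing $\overline B$, $\overline H$ and $\operatorname{supp}\chi$. Then $(u^\flat,p^\flat)\in\mathcal X\times\mathcal P$, and this pair equals $(u,p)$ near $K$.

Apply Theorem II.1 with $k=0$, with the connected set $\mathcal O=\Omega\setminus K$, and with $\omega\Subset\Omega\setminus\overline B$. We obtain a solution of (6) near $\overline B$. In a neighbourhood of $K$, it differs from $(u,p)$ by the restriction of an arbitrarily small element of $\mathcal X\times\mathcal P$.

Now repeat this step with $\overline B$ in place of $K$, and continue along balls whose radii tend to infinity. At the $j$-th step, make the error on the preceding compact set smaller than $2^{-j}\varepsilon$, both in the norms of the statement and in the Sobolev norms defining strong solutions. The sequence converges on every ball, and its limit has the required properties. ∎

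*Remark.* No growth condition at infinity is asserted. The topological hypothesis cannot be dropped. Indeed, $u=x/|x|^d$ and $p=-|u|^2/2$ solve (6) near the unit sphere, and $u$ has nonzero flux through it.

## III. Stirring by potential flows

This section is purely kinematic. We write $[F,G]=(F\cdot\nabla)G-(G\cdot\nabla)F$.

**Proposition III.1 (Stirring).** *There are constants $\Lambda\ge\mathrm e^5$, $\rho\ge8$ and $C_0$, depending only on $d$, with the following property. Let $e$ be a unit vector and let $0<\kappa\le1/2$. For every sufficiently large integer $N$ there is a smooth divergence-free field $V_N(\sigma,x)$ on $[0,1]\times\mathbb R^d$ such that:*

1. *$V_N=\nabla\Pi_N+V_N^{\rm in}+V_N^{\rm out}$, where $\Pi_N$ and $V_N^{\rm out}$ are smooth and supported in $B_\rho$, and $V_N^{\rm in}$ is smooth and supported in $B_1$;*
2. *$\|V_N\|_{C^2}\le\Lambda^N$ and $\|V_N^{\rm out}\|_{C^2}\le\Lambda^{-2N}$, the norms being taken in $(\sigma,x)$;*
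3. *the flow $\Phi^N_\sigma$ of $V_N$, with $\Phi^N_0=\mathrm{id}$, satisfies*
$$
\sup_{0\le\sigma\le1}\|\Phi^N_\sigma-\mathrm{id}\|_{C^3(\mathbb R^d)}\le C_0\kappa,\qquad \Phi^N_1\big(B(-e,\kappa/2)\big)\subset B_1 .
$$

*Proof.* For a scalar function $\psi$, define the divergence-free field
$$
\mathcal W[\psi]=(\Delta\psi)e-\nabla\partial_e\psi .
$$
Fix a radial $\psi\in C_c^\infty(B_3)$ equal to $|x|^2/(2d-2)$ on $B_2$. Then $W:=\mathcal W[\psi]$ equals $e$ on $B_2$. The flow $\Psi_\sigma$ of $\kappa W$ is within $C\kappa$ of the identity in $C^3$, and $\Psi_1$ maps $\overline{B(-e,\kappa/2)}$ into $\overline B_{1-\kappa/2}$. Property 3 will therefore follow once we show that $\Phi^N_\sigma\to\Psi_\sigma$ in $C^3$, uniformly in $\sigma$.

In this proof, constants depend only on $d$. In particular they do not depend on $\rho$, which is chosen last.

*Step 1: Brackets of multipoles.* For $n\ge1$, let $(S_{n,\iota})_\iota$ be an orthogonal basis of the real spherical harmonics of degree $n$. We give its elements equal norms, normalized so that $\sum_\iota S_{n,\iota}^2=1$. With $r=|x|$, put
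$$
h_{n,\iota}=r^{2-d-n}S_{n,\iota}(x/r),\qquad l=n+d-1 .
$$
These functions are harmonic for $r>0$. The matrix $\sum_\iota\nabla h_{n,\iota}\otimes\nabla h_{n,\iota}$ is homogeneous of degree $-2l$ and equivariant under the orthogonal group. It therefore equals
$$
r^{-2l}\Big(b_nI+(a_n-b_n)\frac{x\otimes x}{r^2}\Big),\qquad a_n=(n+d-2)^2,\quad b_n=\frac{n(n+d-2)}{d-1}.
$$
The value $a_n$ comes from the radial derivative, and $b_n$ from the identity $\sum_\iota|\nabla_{\mathbb S^{d-1}}S_{n,\iota}|^2=n(n+d-2)$. Applying this matrix to $e$ gives
$$
\beta:=\sum_\iota\partial_eh_{n,\iota}\,\nabla h_{n,\iota}=c_nr^{-2l}e-\frac{a_n-b_n}{2l}\nabla\big((x\cdot e)r^{-2l}\big),
$$
where $c_n=b_n+(a_n-b_n)/(2l)\ge1$.

For divergence-free fields, $[F,G]_i=\sum_j\partial_j(F_jG_i-G_jF_i)$. Moreover,
$$
\partial_j\partial_eh\,\partial_ih-\partial_jh\,\partial_i\partial_eh=\partial_j(\partial_eh\,\partial_ih)-\partial_i(\partial_eh\,\partial_jh).
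$$
Since $\Delta-\nabla\operatorname{div}$ annihilates gradients, we obtain
$$
\sum_\iota[\nabla\partial_eh_{n,\iota},\nabla h_{n,\iota}]=\Delta\beta-\nabla\operatorname{div}\beta=c_n\mathcal W[r^{-2l}].\tag{7}
$$

*Step 2: Only multipoles of high order are needed.* For $r\ge1/2$, write $\psi(x)=\psi_*(s)$ with $s=1/(4r^2)$. The function $\psi_*$ is smooth on $[0,1]$ and vanishes on $[0,1/36]$. Its Bernstein polynomial of degree $36N$ is
$$
P_N(s)=\sum_{l=N+1}^{36N}\psi_*\Big(\frac l{36N}\Big)\binom{36N}{l}s^l(1-s)^{36N-l}.
$$
It contains only the powers $s^l$ with $N<l\le36N$. The sum of the moduli of its coefficients is at most $3^{36N}\|\psi_*\|_\infty$.

Bernstein polynomials of a smooth function converge to it with all derivatives [22]. Hence $\psi_N(x):=P_N(1/(4r^2))$ converges to $\psi$ with all derivatives, uniformly on $\{r\ge1/2\}$. For $N\ge d$, formula (7) gives
$$
\kappa\mathcal W[\psi_N]=\frac12\sum_{j=1}^J[F_j,G_j]\qquad(r>0),\tag{8}
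$$
where $J$ grows polynomially in $N$. Here $F_j=\nabla f_j$ and $G_j=\nabla g_j$, with $f_j,g_j$ harmonic and homogeneous of degrees between $-36N$ and $-N$. The bound $|S_{n,\iota}|\le1$ and interior estimates for harmonic functions yield
$$
|\partial^\alpha f_j|+|\partial^\alpha g_j|\le C^Nr^{-N}\qquad(r\ge1/2,\ |\alpha|\le10).\tag{9}
$$

*Step 3: Definition of the field.* Choose $\chi\in C_c^\infty(\{1/2<r<\rho\})$ equal to $1$ for $3/4\le r\le\rho/2$. We choose it so that $r|\partial^\alpha\chi|$ is bounded independently of $\rho$ for each $\alpha\neq0$.

If $F$ is divergence free and homogeneous of degree $-\mu$, then
$$
\sum_j\partial_j(x_jF_i-x_iF_j)=(d-1-\mu)F_i,
$$
where the subscripts now denote components. Thus, for $\mu\ge d$, the field
$$
\overline F_i=\frac1{d-1-\mu}\sum_j\partial_j\big(\chi\,(x_jF_i-x_iF_j)\big)
$$
is smooth, divergence free, supported in $B_\rho$, and equal to $F$ for $3/4\le r\le\rho/2$.

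Apply this truncation to the fields in (8), and put
$$
Y(\theta,x)=\sum_{j=1}^Jj^{-1/2}\big(\cos(j\theta)\overline F_j(x)+\sin(j\theta)\overline G_j(x)\big),\qquad Y'=\partial_\theta Y.
$$
The mean of $(Y\cdot\nabla)Y'$ over a period is the divergence-free field
$$
\overline W=\tfrac12\sum_j[\overline F_j,\overline G_j].
$$
Define
$$
Z=\kappa\mathcal W[\psi+\chi(\psi_N-\psi)]-\overline W\ \text{ in }B_1,\qquad Z=0\ \text{ elsewhere}.
$$
By (8), $Z$ vanishes for $r\ge3/4$, so it is smooth and divergence free. Let $Y_2$ be the periodic solution of
$$
\partial_\theta Y_2=(Y\cdot\nabla)Y'-\overline W,\qquad Y_2(0,\cdot)=0.
$$

By (9), there is $C_1\ge2$ such that $C_1^N$ bounds the $C^8$ norm of $Y$ and the $C^6$ norms of $\overline W$, $Z$ and $Y_2$. Set
$$
\lambda=C_1^{4N},\qquad V_N(\sigma,x)=\lambda Y'(\lambda^2\sigma,x)+Z(x).
$$
Define $\Pi_N$ by the same sum as $\lambda Y'(\lambda^2\sigma,\cdot)$, with $\chi f_j,\chi g_j$ in place of $\overline F_j,\overline G_j$. The difference $V_N-\nabla\Pi_N$ vanishes for $3/4\le r\le\rho/2$. Let $V_N^{\rm in}$ and $V_N^{\rm out}$ be its inner and outer parts. This gives property 1.

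By (9), we can fix $\Lambda\ge\mathrm e^5$, independent of $\rho$, such that
$$
\|V_N\|_{C^2}\le\Lambda^N,\qquad \|V_N^{\rm out}\|_{C^2}+\|\overline W\|_{C^4(\{r\ge\rho/2\})}\le\Lambda^N(2/\rho)^N .
$$
The choice $\rho=2\Lambda^3$ gives property 2. Together with (8) and Step 2, it also gives
$$
\overline W+Z\longrightarrow\kappa W\quad\text{in }C^4(\mathbb R^d).\tag{10}
$$

*Step 4: Averaging.* The maps
$$
\Theta_\theta=\mathrm{id}+\lambda^{-1}Y(\theta,\cdot)+\lambda^{-2}Y_2(\theta,\cdot)
$$
tend to the identity in $C^5$, uniformly in $\theta$. They are therefore diffeomorphisms for large $N$. Write $\Phi^N_\sigma=\Theta_{\lambda^2\sigma}\circ\Xi_\sigma$. Then $\partial_\sigma\Xi_\sigma=H_N(\sigma,\Xi_\sigma)$, where, with $\theta=\lambda^2\sigma$,
$$
H_N=(D\Theta)^{-1}\big(\lambda Y'\circ\Theta-\lambda Y'-\partial_\theta Y_2+Z\circ\Theta\big).
$$
Taylor's formula gives, in $C^4(\mathbb R^d)$,
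$$
\lambda(Y'\circ\Theta-Y')=(Y\cdot\nabla)Y'+O(\lambda^{-1}C_1^{3N}).
$$
We also have $Z\circ\Theta-Z=O(\lambda^{-1}C_1^{2N})$ and $(D\Theta)^{-1}-I=O(\lambda^{-1}C_1^N)$ in the same norm. Consequently,
$$
H_N=\overline W+Z+O(C_1^{-N}).
$$
By (10), $H_N\to\kappa W$ in $C([0,1];C^4(\mathbb R^d))$. In addition, $\Xi_0=\Theta_0^{-1}\to\mathrm{id}$ in $C^4$. Continuous dependence for ordinary differential equations shows that $\Xi_\sigma$, and hence $\Phi^N_\sigma$, tends to $\Psi_\sigma$ in $C^3$, uniformly in $\sigma$. ∎

## IV. Relocation of forces

In this section we prove Theorem II.1. The field $V_N$ is exponentially large, so a direct stability estimate around it would be useless. Its flow, however, is close to the identity. After changing variables by this flow, only a perturbation of the original problem remains.

### A. Preliminaries

Fix a closed ball $D\subset\omega$. Let $\varphi_i$ be harmonic in $\Omega$ with $\partial_\nu\varphi_i=\xi_i\cdot\nu$. By analyticity, the fields $\nabla\varphi_i$ are linearly independent on $D$. We may thus choose smooth fields $\eta_1,\dots,\eta_k$, supported in $D$, with
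$$
\int_\Omega\eta_j\cdot\nabla\varphi_i=\delta_{ij}.
$$
They will serve to keep $\ell$ exactly fixed.

**Lemma IV.1 (Perturbation with fixed outputs).** *There is $\kappa_0>0$ such that the following holds for every $(u,p)\in\mathcal X\times\mathcal P$. Let $\mathcal D_N$ be linear differential operators in $x$, of order at most two, whose coefficients have $L^\infty$ norm at most $\kappa_0$. Let $\mathcal E_N$ be maps from the unit ball of $\mathcal X_0$ to $\mathcal F$ such that $\mathcal E_N(0)$ and the Lipschitz constants of $\mathcal E_N$ tend to zero.*

*Then, for large $N$, the system*
$$
\mathcal N(u+m,p+\pi)+\mathcal D_Nm+\mathcal E_N(m)=\mathcal N(u,p)+\sum_ja_j(t)\eta_j,\qquad\ell(m,\pi)=0\tag{11}
$$
*has a solution $(m,\pi,a)\in\mathcal X_0\times\mathcal P_0\times L^q(0,T)^k$, and this solution tends to zero as $N\to\infty$.*

It is essential below that $\kappa_0$ does not depend on $(u,p)$.

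*Proof.* Consider first the linear map
$$
L_N(m,\pi,a)=\Big(m_t-\Delta m+\nabla\pi+(u\cdot\nabla)m+(m\cdot\nabla)u+\mathcal D_Nm-\sum_ja_j\eta_j,\ \ \ell(m,\pi)\Big).
$$
By (F2), we may use $g=m_t-\Delta m+\nabla\pi$ as the unknown in place of $(m,\pi)$. Truncating $g$ after time $t$ and using (F1) and (F2), we get
$$
\|m\|_{L^q(0,t;W^{2,q})}+\|m(t)\|_{C^1}\le C\|g\|_{L^q((0,t)\times\Omega)}.\tag{12}
$$
Multiplying the definition of $g$ by $\nabla\varphi_i$ and integrating by parts gives
$$
\ell_i(m,\pi)=-\int_\Omega g\cdot\nabla\varphi_i+\int_{\partial\Omega}\partial_\nu m\cdot(\xi_i-\nabla\varphi_i).
$$

Thus $L_N$ is the sum of three maps. The first is
$$
(g,a)\longmapsto\Big(g-\sum_ja_j\eta_j,\ \Big(-\int_\Omega g\cdot\nabla\varphi_i\Big)_i\Big).
$$
It acts at each time separately, and it is invertible by the choice of the $\eta_j$. The second is $(\mathcal D_Nm,0)$, which by (12) has norm at most $C\kappa_0$ on every interval $(0,t)$. The third is bounded at time $t$ by $C_u\|m(t)\|_{C^1}$.

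Choose $\kappa_0$ small enough for the second map to be absorbed by the first. This choice does not involve $u$. By (12), the quantity $A(t)=\int_0^t(\|g\|_{L^q(\Omega)}^q+|a|^q)$ satisfies
$$
A(t)\le C\|L_N(m,\pi,a)\|^q+C_u\int_0^tA(s)\,ds .
$$
Gronwall's lemma gives an a priori bound independent of $N$. The bound persists when the second and third maps are multiplied by a parameter in $[0,1]$. By the method of continuity, $L_N$ is invertible and $\|L_N^{-1}\|\le C'_u$.

System (11) is the fixed point problem
$$
(m,\pi,a)=L_N^{-1}\big(-(m\cdot\nabla)m-\mathcal E_N(m),\,0\big).
$$
By (F1), for large $N$ the right-hand side is a contraction of the closed ball of radius $2C_u'\|\mathcal E_N(0)\|_{\mathcal F}$. ∎

Transport by a flow destroys the condition $\operatorname{div}u=0$. Restoring it with the Leray projection would create a rapidly varying velocity at the wall. The next lemma avoids this by using the freedom available inside $B_1$. The constants $\Lambda$ and $\rho$ are those of Proposition III.1.

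**Lemma IV.2 (Localized correction of the divergence).** *There are $R>\rho$ and $C$, depending only on $d$ and $q$, with the following property. For every $N$ there is a linear map*
$$
g\longmapsto\mathcal C_Ng=\nabla\phi_g+c_g^{\rm in}+c_g^{\rm out},
$$
*defined on the fields $g\in L^q(\mathbb R^d)^d$ supported in $\overline B_\rho$, such that $\operatorname{div}(g+\mathcal C_Ng)=0$ and*
$$
\|\mathcal C_Ng\|_{L^q}\le C\mathrm e^{N/(2q)}\|g\|_{L^q},\qquad\|c_g^{\rm out}\|_{C^2}\le C\Lambda^{-2N}\|g\|_{L^q}.\tag{13}
$$
*The terms $\phi_g$, $c_g^{\rm in}$ and $c_g^{\rm out}$ are linear in $g$ and supported in $\overline B_R$, and $c_g^{\rm in}$ is supported in $B_1$. For each $N$, the map $g\mapsto\phi_g$ is bounded from $L^q$ to $W^{1,q}$, and $\mathcal C_N$ is bounded in the $W^{2,q}(\mathbb R^d)$ norm.*

*Proof.* Fix a nonzero function $\eta\ge0$ in $C_c^\infty(B_1)$. Polynomials $P$ of degree at most $n$ satisfy
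$$
\|P\|_{C^2(B_\rho)}\le C^{n+1}\|P\|_{L^2(\eta\,dx)}.
$$
This follows by expanding $P$ in Legendre polynomials on a cube where $\eta$ is bounded below.

Let $P_g$ be the vector polynomial of degree at most $n$ such that $\eta P_g$ and $g$ have the same moments up to order $n$. Put $c_g^{\rm in}=-\eta P_g$. Since $\int\eta|P_g|^2=\int g\cdot P_g$, there is $C_2=C_2(d,q)\ge2$ such that
$$
\|c^{\rm in}_g\|_{C^2}\le C_2^{n+1}\|g\|_{L^q}.
$$

The moments of $g'=g+c_g^{\rm in}$ vanish up to order $n$. Let $\mathcal G$ be the fundamental solution of $\Delta$, and put
$$
\phi^0=-\sum_i\partial_i\mathcal G*g'_i,\qquad\text{so that}\qquad\Delta\phi^0=-\operatorname{div}g'.
$$
In this convolution we may subtract from $y\mapsto\nabla\mathcal G(x-y)$ its Taylor polynomial of degree $n$ at $y=0$. The derivative estimates for harmonic functions then give a constant $C_3=C_3(d)$ such that, for $R\ge2C_3\rho$,
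$$
|\partial^\alpha\phi^0(x)|\le C(C_2C_3\rho/R)^{n+1}\|g\|_{L^q}\qquad(|x|\ge R/4,\ |\alpha|\le3).\tag{14}
$$

Take $\chi\in C_c^\infty(B_{3R/4})$ equal to $1$ on $B_{R/2}$, and set $\phi_g=\chi\phi^0$. The function
$$
\operatorname{div}(g'+\nabla\phi_g)=2\nabla\chi\cdot\nabla\phi^0+\phi^0\Delta\chi
$$
has mean zero and compact support in the annulus $\{R/4<|x|<R\}$. Define $c_g^{\rm out}$ as minus its image under the operator (F3) of that annulus. Then $\operatorname{div}(g+\mathcal C_Ng)=0$.

Choose $\delta>0$ with $C_2^\delta\le\mathrm e^{1/(2q)}$, and let $n=\lfloor\delta N\rfloor$. Then choose $R\ge 2C_3\rho$ so large that $(C_2C_3\rho/R)^\delta\le\Lambda^{-2}$. The second bound in (13) follows from (14), (F3) and the embedding $W^{3,q}\subset C^2$. The first bound and the mapping properties follow from the Calderón–Zygmund estimates. ∎

### B. Moving a force across a sphere

**Proposition IV.3 (One relocation step).** *Suppose that $\overline{B(x_0,Rr)}\subset\mathcal O\setminus D$, and let $x_1\in\partial B(x_0,r)$. There is a ball $B'\subset B(x_0,2r)$, centred at $x_1$, with the following property.*

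*Let $f_0=\alpha(t)b(x)$, where $\alpha\in C^\infty([0,T])$ and $b\in C_c^\infty(B')^d$ is divergence free. Then every $(u,p)\in\mathcal X\times\mathcal P$ has, for every $\varepsilon>0$, an $\varepsilon$-modification $(\tilde u,\tilde p)$ in $\mathcal O$ such that*
$$
\mathcal N(\tilde u,\tilde p)-\mathcal N(u,p)+f_0\in\mathcal F\big(B(x_0,r)\cup D\big).
$$

The idea is to replace $f_0$ by many short kicks. Before each kick, the fluid in $B'$ is carried into $B(x_0,r)$. It receives the kick there and is then carried back.

*Proof.* The scaling $u\mapsto ru(r^2t,x_0+rx)$, $p\mapsto r^2p(r^2t,x_0+rx)$ preserves the form of the problem. We may therefore assume that $B(x_0,r)=B_1$.

*Step 1: Notation and choice of $B'$.* For a vector field $y$, let $(Dy)_{ij}=\partial_jy_i$ and $\operatorname{rot}y=Dy-(Dy)^{\mathsf T}$. Then $\operatorname{rot}\nabla\phi=0$. For divergence-free $y$, with the divergence of a matrix taken row by row,
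$$
\mathcal N(y,p)=y_t+(\operatorname{rot}y)y-\operatorname{div}\operatorname{rot}y+\nabla\big(p+\tfrac12|y|^2\big).\tag{15}
$$

For a diffeomorphism $\Phi$, put $\Phi^*y=(D\Phi)^{\mathsf T}(y\circ\Phi)$, and let $\Phi_*$ be the inverse of $\Phi^*$. We have $\Phi_*\nabla\phi=\nabla(\phi\circ\Phi^{-1})$. If $\partial_t\Phi=U\circ\Phi$ and $M=\Phi_*y$, the chain rule gives
$$
\Phi_*y_t=M_t+(DM)U+(DU)^{\mathsf T}M=M_t+(\operatorname{rot}M)U+\nabla(U\cdot M).\tag{16}
$$

The expression
$$
\mathcal D^\Phi y=\operatorname{div}\operatorname{rot}y-\Phi^*\operatorname{div}\operatorname{rot}\Phi_*y
$$
defines a differential operator of order at most two. For $\Phi$ near the identity, its coefficients are $O(\|\Phi-\mathrm{id}\|_{C^3})$. Fix $\kappa\le1/2$ so small that, whenever $\|\Phi-\mathrm{id}\|_{C^3}\le C_0\kappa$, these coefficients are bounded by $\kappa_0$ and $|D\Phi-I|\le1/2$.

Apply Proposition III.1 with $e=-x_1$, and put $B'=B(x_1,\kappa/2)$. This ball does not depend on $(u,p)$. In the rest of the proof, constants may depend on everything except $N$.

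*Step 2: The pulses.* Divide $(0,T)$ into $N$ equal intervals. At the centre of each, take an interval of length $\mathrm e^{-N}/N$, which we call a pulse. The union $I_N$ of the pulses has measure $\mathrm e^{-N}$.

Choose a smooth function $\sigma_N:[0,T]\to[0,1]$, supported in $I_N$ and equal to $1$ on the middle third of each pulse. For large $N$ we may assume that $|\sigma_N'|\le\mathrm e^{2N}$ and $|\sigma_N''|\le\mathrm e^{4N}$. Put
$$
\Phi(t,\cdot)=\Phi^N_{\sigma_N(t)},\qquad U(t,x)=\sigma_N'(t)V_N(\sigma_N(t),x).
$$
Then $\partial_t\Phi=U\circ\Phi$. The map $\Phi$ is the identity for $t\notin I_N$, and also for $x\notin B_\rho$.

Next choose a smooth function $\alpha_N$, supported in the middle thirds of the pulses, with $|\alpha_N|\le C\mathrm e^N$. On each of the $N$ intervals, we require it to have constant sign and the same integral as $\alpha$. The divergence-free field
$$
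z_N(t,x)=b(x)\int_0^t(\alpha_N-\alpha)
$$
vanishes at $t=0$ and at $t=T$, and $\sup_t\|z_N(t)\|_{C^2}\le C/N$. By property 3 of Proposition III.1,
$$
\Phi_*(\alpha_Nb)\ \text{ is supported in }B_1.\tag{17}
$$

*Step 3: The new velocity and pressure.* For $(m,\pi)\in\mathcal X_0\times\mathcal P_0$, still to be chosen, define
$$
y=u+m,\qquad\hat y=y+z_N,\qquad M=\Phi_*\hat y,\qquad g=M-\hat y,\qquad c=\mathcal C_Ng .
$$
Note that $g$ is supported in $\overline B_\rho$ and vanishes for $t\notin I_N$. Set
$$
\tilde u=U+M+c .
$$
By Proposition III.1 and Lemma IV.2, outside $B_1$ we have $U+c=\nabla Q+E$, where
$$
Q=\sigma_N'\Pi_N(\sigma_N,\cdot)+\phi_g,\qquad E=\sigma_N'V_N^{\rm out}(\sigma_N,\cdot)+c_g^{\rm out}.
$$
Define $\tilde p$ by
$$
\tilde p+\tfrac12|\tilde u|^2=\big(p+\pi+\tfrac12|y|^2\big)\circ\Phi^{-1}-Q_t+U\cdot M .
$$

We have $\operatorname{div}\tilde u=\operatorname{div}(g+c)=0$. The map $\Phi$ is smooth, and the operators of Lemma IV.2 do not depend on time. Hence $(\tilde u,\tilde p)\in\mathcal X\times\mathcal P$. Moreover,
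$$
(\tilde u,\tilde p)=(u+m,p+\pi)\ \text{ outside }\overline B_R,\qquad \tilde u=u+m\ \text{ at }t=0\text{ and }t=T.\tag{18}
$$

Outside $B_1$ we have
$$
\tilde u_t=M_t+\nabla Q_t+E_t,\qquad \operatorname{rot}\tilde u=\operatorname{rot}M+\operatorname{rot}E.
$$
Insert these identities in (15). By (16), the large term $(\operatorname{rot}M)U$ is absorbed into the time derivative. We find that, outside $B_1$,
$$
\mathcal N(\tilde u,\tilde p)=\Phi_*\Big(\hat y_t+\nabla\big(p+\pi+\tfrac12|y|^2\big)\Big)+(\operatorname{rot}M)(M+c)-\operatorname{div}\operatorname{rot}M+S,\tag{19}
$$
where
$$
S=E_t+(\operatorname{rot}E)\tilde u-\operatorname{div}\operatorname{rot}E .
$$

Let $f=\mathcal N(u,p)$. We require that, in all of $\Omega$, the right-hand side of (19) be equal to
$$
f-f_0+\Phi_*(\alpha_Nb)+\sum_ja_j\eta_j .\tag{20}
$$
Apply $\Phi^*$ to this requirement, and use $\hat y_t=y_t+\alpha_Nb-f_0$ and $\Phi^*\eta_j=\eta_j$. The terms $\alpha_Nb$ cancel. What remains is the first equation of (11), with $\mathcal D_N=\mathcal D^\Phi$ and $\mathcal E_N=\mathcal E^1+\mathcal E^2+\mathcal E^3+\mathcal E^4$, where
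$$
\begin{aligned}
\mathcal E^1&=(\operatorname{rot}\hat y)\hat y-(\operatorname{rot}y)y-\Phi^*\operatorname{div}\operatorname{rot}\Phi_*z_N,\\
\mathcal E^2&=\Phi^*\big((\operatorname{rot}M)(M+c)\big)-(\operatorname{rot}\hat y)\hat y,\\
\mathcal E^3&=\mathcal D^\Phi u+(f-f_0)-\Phi^*(f-f_0),\\
\mathcal E^4&=\Phi^*S .
\end{aligned}
$$

*Step 4: Estimate of the remainders.* Each $\mathcal E^i$ is a continuous polynomial map of degree at most two in $m$. It therefore suffices to show that its supremum over the unit ball of $\mathcal X_0$ tends to zero. Its Lipschitz constant on that ball then tends to zero too.

On this ball, $y$, $\hat y$ and $M$ are bounded in $C([0,T];C^1(\overline\Omega))$, by (F1). The operators $\Phi^*$ and $\Phi_*$ are uniformly bounded on $L^q$ and on $W^{2,q}$.

* The bound on $z_N$ gives $\|\mathcal E^1\|_{\mathcal F}\le C/N$.

* The term $\mathcal E^2$ vanishes for $t\notin I_N$. For $t\in I_N$, its norm in $L^q(\Omega)$ is at most $C\mathrm e^{N/(2q)}$, by (13). Hence
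$$
\|\mathcal E^2\|_{\mathcal F}\le C\mathrm e^{N/(2q)}|I_N|^{1/q}=C\mathrm e^{-N/(2q)}.
$$

* The term $\mathcal E^3$ also vanishes for $t\notin I_N$. Since $|I_N|\to0$,
$$
\|\mathcal E^3\|_{\mathcal F}^q\le C\int_{I_N}\big(\|u\|_{W^{2,q}}^q+\|f-f_0\|_{L^q}^q\big)\,dt\longrightarrow0 .
$$

* For $\mathcal E^4$, note that $\|U(t)\|_{C^1}\le\mathrm e^{2N}\Lambda^N$ and $\|\hat y_t\|_{\mathcal F}\le C\mathrm e^N$. By (13) and (16),
$$
\sup_t\|\tilde u(t)\|_{L^q}+\|g_t\|_{\mathcal F}\le C\mathrm e^{2N}\Lambda^N .
$$
The bounds on $V_N^{\rm out}$ and $c^{\rm out}$ then give
$$
\sup_t\|E(t)\|_{C^2}\le C\mathrm e^{2N}\Lambda^{-2N},\qquad\|E_t\|_{\mathcal F}\le C\Lambda^{-2N}\big(\mathrm e^{4N}+\mathrm e^{2N}\Lambda^N\big).
$$
Therefore $\|\mathcal E^4\|_{\mathcal F}\le C\mathrm e^{4N}\Lambda^{-N}\le C\mathrm e^{-N}$.

Lemma IV.1 now provides, for large $N$, a solution $(m,\pi,a)$ of (11) that tends to zero. By (18), $(\tilde u,\tilde p)$ is an $\varepsilon$-modification of $(u,p)$ in $\mathcal O$ once $N$ is large enough. By (17), (19) and (20), we have $\mathcal N(\tilde u,\tilde p)=f-f_0$ outside $B_1\cup D$. ∎

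### C. Conclusion of the proof of Theorem II.1

Call $f_0\in\mathcal F$ *removable* if every $(u,p)\in\mathcal X\times\mathcal P$ has, for every $\varepsilon>0$, an $\varepsilon$-modification in $\mathcal O$ such that
$$
\mathcal N(\tilde u,\tilde p)-\mathcal N(u,p)+f_0\in\mathcal F(\omega).
$$
Let $\mathcal R$ be the set of removable forces. It suffices to prove that $\mathcal F(\mathcal O)\subset\mathcal R$, since we can then take $f_0=\mathcal N(u,p)$.

*Step 1: Elementary properties of $\mathcal R$.* Clearly $\mathcal F(\omega)\subset\mathcal R$. Composing modifications shows that $\mathcal R+\mathcal R\subset\mathcal R$. If $\alpha$ is smooth and $\phi\in C_c^\infty(\mathcal O)$, then $\alpha(t)\nabla\phi\in\mathcal R$, as we see by replacing $p$ with $p-\alpha\phi$.

The set $\mathcal R$ is also closed in $\mathcal F$. Indeed, let $f_N\in\mathcal R$ converge to $f_0$, and fix $(u,p)$. Apply Lemma IV.1 with $\mathcal D_N=0$ and with the constant maps $\mathcal E_N=f_0-f_N$. For large $N$, it gives an $\varepsilon/2$-modification whose residual is $\mathcal N(u,p)-f_0+f_N$ modulo $\mathcal F(\omega)$. A second $\varepsilon/2$-modification removes $f_N$.

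*Step 2: Crossing a sphere.* In the situation of Proposition IV.3, suppose that $\mathcal F(B(x_0,r))\subset\mathcal R$. We claim that $\mathcal F(B')\subset\mathcal R$.

If $b\in C_c^\infty(B')^d$ is divergence free, the proposition exchanges $\alpha b$ for a force supported in $B(x_0,r)\cup D$. That force is removable, so $\alpha b\in\mathcal R$. By Step 1, $\mathcal R$ then contains all finite sums of the forces
$$
\alpha(t)\,(b+\nabla\phi+b'),
$$
where $\phi\in C_c^\infty(B')$ and $b'\in L^q(B'\cap B(x_0,r))^d$.

The fields $b+\nabla\phi+b'$ are dense in $L^q(B')^d$. To see this, consider an element of the dual space that annihilates all of them. It is curl free and divergence free in $B'$, hence harmonic. It also vanishes on the nonempty open set $B'\cap B(x_0,r)$, so it is zero. The finite sums above are thus dense in $\mathcal F(B')$, and the claim follows because $\mathcal R$ is closed.

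*Step 3: Connectedness.* Since $d\ge2$, the open set $\mathcal O'=\mathcal O\setminus D$ is connected. Let $\mathcal U$ be the set of points of $\mathcal O'$ that have a neighbourhood $B$ with $\mathcal F(B)\subset\mathcal R$. This set is open and contains $\omega\setminus D\neq\emptyset$. By finite coverings and Step 1, $\mathcal F(\mathcal U)\subset\mathcal R$.

Suppose that $\mathcal U\ne\mathcal O'$. Then $\mathcal U$ has a boundary point in $\mathcal O'$. Take $x_0\in\mathcal U$ so close to that point that $r=\operatorname{dist}(x_0,\mathbb R^d\setminus\mathcal U)$ satisfies $\overline{B(x_0,Rr)}\subset\mathcal O'$. This is possible because $R$ depends only on $d$ and $q$.

We have $B(x_0,r)\subset\mathcal U$, and some point $x_1\in\partial B(x_0,r)$ does not belong to $\mathcal U$. But Step 2 shows that $x_1\in\mathcal U$, a contradiction. Hence $\mathcal U=\mathcal O'$, and
$$
\mathcal F(\mathcal O)=\mathcal F(\mathcal O')+\mathcal F(D)\subset\mathcal R .\qquad∎
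$$

## V. Open problems

* **Cost of tracking.** Each relocation step is applied to the very large solution produced by the previous one, so the proof gives no useful bound on the control. Is there a bound exponential in a power of $1/\varepsilon$, as there is for the one-dimensional heat equation [1]?

* **Exactly trackable stresses.** The exact identities (5) rely on the instantaneous action of the pressure. We do not know which purely tangential outputs can be tracked exactly. The torque on a ball is the simplest example.

* **Higher regularity in time.** The pulses leave a pressure error that we estimate only in $L^q(0,T)$, for a finite $q$. We do not know whether Theorem II.3 holds in the $C^\infty$ topology, or what growth at infinity it requires.

* **Other models.** The flows of Section III also transport scalars. This suggests that the heat flux and the wall stress can be tracked together in the Boussinesq system. Compressible fluids seem to need a different idea.

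## VI. Conclusions

We have shown that a localized control of the Navier–Stokes equations can track any compatible stress history on a no-slip wall to arbitrary accuracy, and can track the drag and lift exactly. This holds in every dimension $d\ge2$, on every time interval, and without smallness or geometric assumptions on the control region. The equations also have the Runge approximation property.

For linear equations, such statements follow from unique continuation by duality. Here they follow from a direct construction, in which oscillating potential flows carry the action of a force, one small ball at a time, through any connected part of the fluid.
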